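\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\acts}{\curvearrowright}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dens}{dens}

\begin{document}

\title[Cartan rigidity and $\ell^2$-Betti numbers]{Cartan rigidity of weakly amenable groups with a non-zero $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
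Popa and Vaes conjectured that a countable group with a non-zero $\ell^2$-Betti number, in any degree, is Cartan-rigid. They proved this for weakly amenable groups in degree one. We prove it for weakly amenable groups in every degree. If such a group is icc, we also show that its von Neumann algebra has no Cartan subalgebra. It follows that $\ell^2$-Betti numbers are isomorphism invariants for the group measure space factors of weakly amenable groups. The proof replaces proper proximality by a dichotomy: a second Cartan subalgebra forces the group either to be inner amenable, or to admit equivariant random self-maps which collapse its Rips complexes to arbitrarily small density.
\end{abstract}

\section{Introduction and statements of main results}

This paper proves a homological criterion for uniqueness of Cartan subalgebras. A countable group $G$ is \emph{Cartan-rigid} if, for every free ergodic probability measure preserving (p.m.p.) action $G\acts (X,\mu)$, every Cartan subalgebra of $L^\infty(X)\rtimes G$ is unitarily conjugate to $L^\infty(X)$. For such groups, classifying the crossed products is the same as classifying the actions up to orbit equivalence. In the paper where they found the first Cartan-rigid groups, Popa and Vaes proposed the following (see also \cite{Po13}).

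\begin{conj*}[\cite{PV14a}]
If $\beta_n^{(2)}(G)>0$ for some $n\geq 1$, then $G$ is Cartan-rigid.
\end{conj*}

The closest known results are these.

\begin{thm}[Theorem 1.2 in \cite{PV14a}, Theorem 1.5 in \cite{BIP21}]\label{known}
A weakly amenable group $G$ is Cartan-rigid if $\beta_1^{(2)}(G)>0$, or if $G$ is properly proximal.
\end{thm}

Ding \cite{Di22} showed that the first hypothesis implies the second. Proper proximality has been established for many families of groups: wreath products, graph products and groups acting on trees in \cite{DKE21}, non-positively curved groups in \cite{HHL20}, and acylindrically hyperbolic groups in \cite{OTY26}. These results rest on a cocycle or on an action on a boundary. An $\ell^2$-cohomology class of degree $n\geq 2$ is not known to provide either one. To our knowledge, the conjecture was therefore available in higher degrees only for groups that carry such a structure for independent reasons, like products of hyperbolic groups \cite{PV14b}.

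Our main result settles the conjecture, in all degrees, for weakly amenable groups.

\begin{thm}\label{main}
Let $G$ be a countable weakly amenable group with $\beta_n^{(2)}(G)>0$ for some $n\geq 1$.
\begin{enumerate}
\item $G$ is Cartan-rigid.
\item If $G$ is icc, then $L(G)$ has no diffuse amenable regular subalgebra. In particular, it has no Cartan subalgebra.
\end{enumerate}
\end{thm}

For instance, the theorem applies to every non-trivial weakly amenable group with a finite classifying space of non-zero Euler characteristic. Popa and Vaes observed that their conjecture would make $\ell^2$-Betti numbers into invariants of group measure space factors. We obtain this in the weakly amenable case.

\begin{cor}\label{betti}
Let $G_1\acts X_1$ and $G_2\acts X_2$ be free ergodic p.m.p. actions of infinite weakly amenable groups. If $L^\infty(X_1)\rtimes G_1\cong (L^\infty(X_2)\rtimes G_2)^t$, then $\beta_n^{(2)}(G_1)=\beta_n^{(2)}(G_2)/t$ for all $n$. In particular, if $0<\beta_n^{(2)}(G_1)<\infty$ for some $n$, then $L^\infty(X_1)\rtimes G_1$ has trivial fundamental group.
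\end{cor}

The analogous statement for group factors fails, by the recently announced isomorphism of the free group factors \cite{OAI26}.

Theorem \ref{main} comes from a second result, which does not mention $\ell^2$-Betti numbers. A \emph{random map} on $G$ consists of a p.m.p. action $G\acts (Y,\mb P)$ and maps $\Phi_y:G\to G$, measurable in $y$, with $\Phi_{sy}(sg)=s\Phi_y(g)$. We call $G$ \emph{collapsible} if, for every non-empty finite $F\subset G$ and every $\eps>0$, there is a random map for which the set
\[
\Phi[F]=\{(\Phi(gs))_{s\in F}: g\in G\}\subset G^F
\]
has density less than $\eps$ (see Section \ref{random}). For the identity map this density is $1$. Thus the condition says that most translates of $F$ have the same image as many other translates.

\begin{thm}\label{dichotomy}
Let $G$ be weakly amenable and let $G\acts (X,\mu)$ be a p.m.p. action. Assume that the action is free or that $G$ is icc. Put $A=L^\infty(X)$ and $M=A\rtimes G$. If $M$ has an amenable regular subalgebra $B$ with $B\not\prec_M A$, then $G$ is inner amenable or collapsible.
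\end{thm}

Both alternatives force all $\ell^2$-Betti numbers to vanish. For inner amenable groups this is a recent theorem of Tucker-Drob \cite{TD26}, and for collapsible groups it is Proposition \ref{acyclic}.

As in Theorem \ref{known}, the proof starts from the relative weak compactness of \cite{PV14a}, which builds on \cite{OP10, Oz12}. In \cite{BIP21} this yields an invariant state on the right invariant functions on the boundary of $G$, and that state contradicts proper proximality. When $G$ is not properly proximal, more information is needed. We extract it by using weak amenability a second time, in Proposition \ref{sqrt}.

\begin{remark}
We do not prove the conjecture in full: weak amenability is essential to our argument. It was recently removed for Bernoulli actions \cite{Be26}, by an argument that uses the Bernoulli deformation. For familiar examples, such as hyperbolic groups, Theorem \ref{main} recovers known results. Its content is that no structure beyond the two hypotheses is needed.
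\end{remark}

Our proof leaves open the following.

\begin{question}
Is every infinite weakly amenable group with a non-zero $\ell^2$-Betti number properly proximal?
\end{question}

\section{Preliminaries}

Groups are countable and probability spaces are standard. The regular representations on $\ell^2G$ are $\lambda_g\delta_t=\delta_{gt}$ and $\rho_g\delta_t=\delta_{tg^{-1}}$. We fix a free ultrafilter $\omega$ on $\mb N$ and write $\mc H^\omega$ for the ultrapower of a Hilbert space $\mc H$.

\subsection{Weak amenability}
A group $G$ is \emph{weakly amenable} if there are $\Lambda\geq 1$ and finitely supported functions $\varphi_j$ on $G$ with $\varphi_j\to 1$ pointwise and $\|\varphi_j\|_{cb}\leq\Lambda$. Here $\|\varphi\|_{cb}$ is the completely bounded norm of $\lambda_g\mapsto\varphi(g)\lambda_g$. If $\|\varphi\|_{cb}\leq \Lambda$, there are vectors $a_s,b_t$ in a Hilbert space with
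\begin{equation}\label{schur}
\varphi(t^{-1}s)=\langle a_s,b_t\rangle,\qquad \|a_s\|^2\leq\Lambda,\qquad \|b_t\|^2\leq\Lambda ;
\end{equation}
see \cite[Appendix D]{BO08}.

\begin{thm}[Theorem 5.1 in \cite{PV14a}]\label{PV}
Let $G$ be weakly amenable and $(Q,\tau)$ a tracial von Neumann algebra. Let $D\subset L(G)\ovt Q$ be an amenable subalgebra, and let $P$ be generated by its normalizer. There are a von Neumann algebra $N$, generated by commuting copies of $Q$ and $P^{op}$, and a net of normal states $\Omega_i$ on $L(G)\ovt N$ with the following properties, where $\theta(u)=1\otimes (u^*)^{op}$.
\begin{enumerate}
\item $\Omega_i(x)\to\tau(x)$ for all $x\in L(G)\ovt Q$.
\item $\Omega_i(u\,\theta(u))\to 1$ for all $u\in\mc U(D)$.
\item $\|\Omega_i\circ\Ad(u\,\theta(u))-\Omega_i\|\to 0$ for all unitaries $u$ normalizing $D$.
\end{enumerate}
\end{thm}

\subsection{Intertwining and inner amenability}
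Let $A,B$ be subalgebras of a separable tracial von Neumann algebra $M$. By \cite[Corollary 2.3]{Po06b}, $B\not\prec_MA$ if and only if there are $b_n\in \mc U(B)$ with $\|E_A(xb_ny)\|_2\to 0$ for all $x,y\in M$. Two Cartan subalgebras of a II$_1$ factor with $B\prec_M A$ are unitarily conjugate \cite[Theorem A.1]{Po06a}.

A group $G$ is \emph{inner amenable} if it has an atomless mean that is invariant under conjugation.

\begin{thm}[Theorem 1.1 in \cite{TD26}]\label{TD}
If $G$ is inner amenable, then $\beta_n^{(2)}(G)=0$ for all $n\geq 0$.
\end{thm}

Suppose that $G$ is not inner amenable. Then the union $F_0$ of its finite conjugacy classes is finite, and the conjugation representation on $\ell^2(G\setminus F_0)$ has spectral gap. Taking convolution powers, we find for every $\delta>0$ a finitely supported probability measure $\nu$ on $G$ such that
\begin{equation}\label{gap}
\sum_{g,k\in G}\nu(g)\,\alpha(g^{-1}kg)\,\alpha(k)\leq \sum_{k\in F_0}\alpha(k)^2+\delta\|\alpha\|_2^2
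\end{equation}
for all non-negative $\alpha\in\ell^2G$.

\subsection{Density and $\ell^2$-Betti numbers}\label{random}
Let $G\acts (Y,\mb P)$ be p.m.p. and let $G$ act diagonally on $G^I$, where $I$ is finite and non-empty. Let $\mc F\subset G^I$ be a fundamental domain. The \emph{density} of an equivariant random subset $S\subset G^I$ is $\dens S=\mb E|S\cap\mc F|$. By mass transport, it does not depend on $\mc F$ and does not increase under equivariant maps.

An equivariant random closed subspace $W\subset\ell^2(G^I)$ has dimension
\[
\dim W=\mb E\sum_{\sigma\in\mc F}\langle P_W\delta_\sigma,\delta_\sigma\rangle .
\]
This is the Murray--von Neumann dimension over $L^\infty(Y)\rtimes G$. It is therefore monotone and satisfies the rank-nullity formula. It extends the $G$-dimension of non-random subspaces, and $\dim\ell^2(S)=\dens S$.

For a finite symmetric set $F\ni e$, let $\Sigma_F$ be the Rips complex whose $n$-simplices are the tuples $(g_0,\dots,g_n)$ with $g_j^{-1}g_l\in F$ for all $j,l$. These complexes exhaust the homogeneous bar complex of $G$. Let $Z_F\subset \ell^2(\Sigma_F^n)$ be the space of cycles, and let $B_F$ be the closure of $\partial\ell^2(\Sigma_F^{n+1})$. Then (see \cite{CG86, Ga02})
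\begin{equation}\label{CG}
\beta_n^{(2)}(G)=\sup_F\ \inf_{F'\supset F}\ \big(\dim Z_F-\dim(Z_F\cap B_{F'})\big).
\end{equation}

\subsection{The basic construction}\label{basic}
Let $G\acts(X,\mu)$ be p.m.p., $A=L^\infty(X)$ and $M=A\rtimes G$. Put $\mc B=\mb B(\ell^2G)\ovt M$, with its natural trace $\Tr$. An operator $T\in\mb B(\ell^2G)$ is identified with $T\otimes 1$. We embed $M$ in $\mc B$ by $\Delta(au_g)=\lambda_g\otimes au_g$, and put $U_g=\Delta(u_g)$. \emph{When an element of $M$ acts on a $\mc B$-module or multiplies an element of $L^2(\mc B)$, it does so through $\Delta$.} Set
\[
\mc D=\ell^\infty(G)\ovt A=L^\infty(G\times X),\qquad \mc A=\mc D\vee\Delta(M)=\mc D\rtimes G .
\]
Thus $\mc A\cong\langle M,e_A\rangle$, and $g\cdot f=U_gfU_g^*$ is the function $(t,x)\mapsto f(g^{-1}t,g^{-1}x)$. The right translations $\sigma_k=\Ad\rho_k$ preserve $\mc D$ and fix $\Delta(M)$ pointwise.

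For $k\in G$, let $P_k$ be the projection of $L^2(\mc B)$ onto $L^2(\mb B(\ell^2G)\ovt A)(1\otimes u_k)$. It commutes with left and right multiplication by $\mb B(\ell^2G)$, and $P_k\circ\Ad U_g=\Ad U_g\circ P_{g^{-1}kg}$. The map $E=P_e$ is the conditional expectation $\mathrm{id}\otimes E_A$, and it sends $\mc A$ onto $\mc D$.

Let $M\subset \mb B(\mc H)$ be a normal representation with commutant $\mc C$. Then $\mc K=\ell^2G\otimes\mc H$ is a $\mc B$-module. The $*$-algebra
\[
\mc W=\mathrm{span}\{\rho_k\otimes c: k\in G,\ c\in\mc C\}
\]
commutes with $\Delta(M)$. For $\xi\in\mc K$, define $S_\xi\in L^2(\mc A)_+$ and $|\xi|\in L^2(\mc D)_+$ by
\[
\langle y\xi,\xi\rangle=\Tr(S_\xi yS_\xi)\quad(y\in\mc A),\qquad \langle d\xi,\xi\rangle=\int d\,|\xi|^2\quad(d\in\mc D).
\]
For $d\in\mc D$ we have $\|dE(S_\xi)\|_2\leq\|dS_\xi\|_2=\|d|\xi|\|_2$. Hence
\begin{equation}\label{dom}
0\leq E(S_\xi)\leq|\xi| .
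\end{equation}
Also, $S_{u\xi}=uS_\xi u^*$ for $u\in\mc U(M)$, and $S_{(1\otimes c)\xi}=S_\xi$ for $c\in\mc U(\mc C)$. By the Powers--St{\o}rmer inequality, the maps $\xi\mapsto S_\xi$ and $\xi\mapsto|\xi|$ are uniformly continuous on bounded sets. They therefore extend to continuous maps on $\mc K^\omega$, with values in $L^2(\mc A)^\omega$ and $L^2(\mc D)^\omega$ and with the same properties.

\begin{defn}
A vector $\xi\in\mc K^\omega$ is \emph{balanced} if there is $\kappa\geq1$ with the following property. For all $g\in G$ and $\eps>0$, there is $w\in\mc W$ with
\[
\|w\|\leq\kappa,\qquad \|w\xi-U_g\xi\|<\eps,\qquad \|w^*\xi-U_g^*\xi\|<\eps .
\]
\end{defn}

\section{Proofs of main theorems}

The proof of Theorem \ref{dichotomy} has three steps. First, if $G$ is not inner amenable, then $S_\xi$ has a non-zero diagonal part for every non-zero balanced vector $\xi$. Second, Theorem \ref{PV} gives a balanced vector for which $S_\xi$ commutes with $B$. The first step then shows that the Fourier support of any unitary of $B$ moves the function $|\xi|$ by a bounded amount. Third, we choose points of a Poisson process according to the translates of $|\xi|^2$, and this gives the collapsing maps. We keep the notation of Section \ref{basic}.

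\subsection{The diagonal part of a balanced vector}

The model is Effros' argument \cite{Ef75}: the squared norms of the Fourier coefficients of an almost central vector form an almost conjugation invariant measure. A balanced vector is invariant only up to right translations, and we use a multiplier $\varphi$ close to $1$ to average these away. Since $\varphi$ need not be positive definite, we have to dominate it by a positive operator which is not translation invariant. The next lemma compares that operator with its translates.

For a finitely supported function $\varphi$, put $R_\varphi=\sum_k\varphi(k)\rho_k$.

\begin{lem}\label{factor}
Let $\varphi$ be finitely supported with $\|\varphi\|_{cb}\leq\Lambda$, where $\Lambda\geq1$. There is $H\in\mb B(\ell^2G)$ with $H\geq 1$ and $\langle H\delta_t,\delta_t\rangle\leq 6\Lambda$ for all $t$, such that the following holds. For all $g\in G$ and $K>0$, writing $H_g=\lambda_gH\lambda_g^*$, there are $L,L'\in\mb B(\ell^2G)$ with
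\[
R_\varphi=H^{1/2}LH_g^{1/2}+H_g^{1/2}L'H^{1/2},\qquad \|L\|\leq K,\qquad \|L'\|\leq K^{-1}.
\]
\end{lem}

\begin{proof}
Write $R=R_\varphi$, so that $\langle R\delta_s,\delta_t\rangle=\varphi(t^{-1}s)$. With the vectors of \eqref{schur}, define a quadratic form on $\mb CG$ by
\[
Q(v)=\Big\|\sum_s v(s)a_s\Big\|^2+\Big\|\sum_t v(t)b_t\Big\|^2 .
\]
Then $Q(\delta_t)\leq2\Lambda$ and $|\langle Rv,v'\rangle|^2\leq Q(v)Q(v')$.

The form $Q$ may be unbounded, so we truncate it by a parallel sum. For a positive quadratic form $q$ on $\mb CG$, let
\[
q^\flat(v)=\inf\{q(v_1)+\|R\|^2\|v_2\|^2: v=v_1+v_2\}.
\]
This is a bounded quadratic form with $q^\flat\leq q$. Suppose that $|\langle Rv,v'\rangle|^2\leq q(v)q'(v')$ for all $v,v'$. Then
\[
|\langle Rv,v'\rangle|\leq q(v_1)^{1/2}q'(v')^{1/2}+\|R\|\|v_2\|\|v'\| ,
\]
so $|\langle Rv,v'\rangle|^2\leq q^\flat(v)\,(q'(v')+\|v'\|^2)$ by Cauchy--Schwarz. The same argument applies to the second variable. Using it once in each variable, with $Q_1=Q^\flat$ and $Q_2=(Q+\|\cdot\|^2)^\flat$, we get
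\[
|\langle Rv,v'\rangle|^2\leq (Q_1(v)+\|v\|^2)\,Q_2(v').
\]
Let $H$ be the operator of the bounded form $Q_1+Q_2+\|\cdot\|^2$. Then $H\geq1$, the diagonal entries of $H$ are at most $4\Lambda+2\leq 6\Lambda$, and $R=H^{1/2}T_1H^{1/2}$ with $\|T_1\|\leq1$. Since $R$ commutes with $\lambda_g$, we also have $R=H_g^{1/2}T_2H_g^{1/2}$ with $\|T_2\|\leq 1$.

Put $T=H^{1/2}H_g^{-1/2}$ and $p=1_{[0,K]}(|T|)$. Then
\begin{align*}
R&=RH_g^{-1/2}pH_g^{1/2}+RH_g^{-1/2}(1-p)H_g^{1/2}\\
&=H^{1/2}(T_1Tp)H_g^{1/2}+H_g^{1/2}\big(T_2(1-p)T^{-1}\big)H^{1/2}.
\end{align*}
Finally, $\|Tp\|\leq K$ and $\|(1-p)T^{-1}\|\leq K^{-1}$.
\end{proof}

The next lemma is a form of Uhlmann's inequality for the fidelity of two states \cite{Uh76}.

\begin{lem}\label{fidelity}
Let $\xi\in\mc K$, $g\in G$ and $w=\sum_k\rho_k\otimes c_k\in\mc W$, and let $\varphi$ be finitely supported. Then
\[
\Big|\sum_k\varphi(k^{-1})\langle U_g\xi,(\rho_k\otimes c_k)\xi\rangle\Big|\leq\|w\|\,\|S_\xi R_\varphi U_gS_\xi\|_1 .
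\]
Moreover, $\Tr(S_\xi TS_\xi)\leq\|\xi\|^2\sup_t\langle T\delta_t,\delta_t\rangle$ for every positive $T\in\mb B(\ell^2G)$.
\end{lem}

\begin{proof}
Represent $\mc B$ on $\ell^2G\otimes\mc K$ by $\pi=\mathrm{id}\otimes\Delta$. This representation commutes with $1\otimes w$. Define an isometry $\iota:\mc K\to\ell^2G\otimes\mc K$ by $\iota(\delta_t\otimes\eta)=\delta_t\otimes\delta_t\otimes\eta$. For the matrix units $e_{s,t}$ we have
\[
\iota^*\pi(e_{s,t}\otimes au_k)\iota=\delta_{s,kt}\,e_{s,t}\otimes au_k .
\]
So $\iota^*\pi(\cdot)\iota$ is the trace preserving conditional expectation of $\mc B$ onto $\mc A$. Consequently $\langle\pi(y)\iota\xi,\iota\xi\rangle=\Tr(S_\xi yS_\xi)$ for all $y\in\mc B$. Taking $y=T$ gives the last assertion.

It also follows that $yS_\xi\mapsto\pi(y)\iota\xi$ extends to a left $\mc B$-linear partial isometry $V:L^2(\mc B)\to\ell^2G\otimes\mc K$. The operator $V^*(1\otimes w)V$ commutes with the left action of $\mc B$. It is therefore right multiplication by some $w'\in\mc B$ with $\|w'\|\leq\|w\|$. Hence
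\[
\langle\pi(R_\varphi U_g)\iota\xi,(1\otimes w)\iota\xi\rangle=\langle R_\varphi U_gS_\xi,S_\xi w'\rangle=\Tr(w'^*S_\xi R_\varphi U_gS_\xi).
\]
Write $\xi=\sum_t\delta_t\otimes\xi(t)$ and $\eta=U_g\xi$. Since $\pi(U_g)\iota\xi=\iota\eta$, the left side equals
\[
\sum_{t,k}\langle R_\varphi\delta_{tk^{-1}},\delta_t\rangle\langle\eta(tk^{-1}),c_k\xi(t)\rangle=\sum_k\varphi(k^{-1})\langle\eta,(\rho_k\otimes c_k)\xi\rangle .\qedhere
\]
\end{proof}

\begin{prop}\label{sqrt}
Assume that $G$ is weakly amenable and not inner amenable. If $\xi\in\mc K^\omega$ is balanced and non-zero, then $E(S_\xi)\neq0$.
\end{prop}

\begin{proof}
We may assume that $\xi$ is represented by unit vectors $\xi_i$. Let $\kappa$ be as in the definition of a balanced vector, and put
\[
C=6\Lambda,\qquad c=\frac1{2\kappa},\qquad K=\frac{2C}{c},\qquad c_0=\frac{c^2}{4CK^2}.
\]
Choose $\nu$ satisfying \eqref{gap} with $\delta=c_0/2C$. For each $g$ in the support of $\nu$, choose $w_g=\sum_k\rho_k\otimes c_{g,k}\in\mc W$ with $\|w_g\|\leq\kappa$ and $\|w_g\xi-U_g\xi\|<1/4$. Next choose a finitely supported $\varphi$ with $\|\varphi\|_{cb}\leq\Lambda$ and $\sum_k|\varphi(k^{-1})-1|\,\|c_{g,k}\|<1/4$ for all these $g$. By Lemma \ref{fidelity}, for $\omega$-almost every $i$, the element $S=S_{\xi_i}$ satisfies
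\begin{equation}\label{lower}
\|SR_\varphi U_gS\|_1\geq c\qquad\text{for all } g\in\mathrm{supp}\,\nu .
\end{equation}
Fix such an $i$. Let $H$ be given by Lemma \ref{factor}; it does not depend on $i$. Put
\[
\zeta=(H^{1/2}S^2H^{1/2})^{1/2}\in L^2(\mc B)_+,\qquad\alpha(k)=\|P_k\zeta\|_2 .
\]
By Lemma \ref{fidelity}, $\|H_g^{1/2}S\|_2^2\leq C$ for every $g\in G$. In particular $\|\alpha\|_2^2=\|\zeta\|_2^2\leq C$.

\textbf{Claim:} $\sum_k\alpha(g^{-1}kg)\alpha(k)\geq c_0$ for all $g\in\mathrm{supp}\,\nu$.

Decompose $R_\varphi$ as in Lemma \ref{factor}. The second summand contributes at most
\[
\|SH_g^{1/2}\|_2\,\|L'\|\,\|H^{1/2}U_gS\|_2\leq C/K=c/2
\]
to \eqref{lower}. For the first summand, put $Y=LU_g$. We have $H_g^{1/2}U_g=U_gH^{1/2}$, and $H^{1/2}S=\zeta v$ for a partial isometry $v$. Thus H\"older's inequality gives
\begin{align*}
c/2\leq\|SH^{1/2}YH^{1/2}S\|_1&\leq\|\zeta Y\zeta\|_1\\
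&\leq\|\zeta^{1/2}\|_4^2\,\|\zeta^{1/2}Y\zeta^{1/2}\|_2=\|\zeta\|_2\,\langle Y\zeta Y^*,\zeta\rangle^{1/2}.
\end{align*}
The projections $P_k$ commute with multiplication by $L$ and $L^*$. Therefore
\[
\frac{c^2}{4C}\leq\sum_k\langle L\,P_k(U_g\zeta U_g^*)\,L^*,P_k\zeta\rangle\leq K^2\sum_k\alpha(g^{-1}kg)\alpha(k),
\]
which proves the claim.

The claim and \eqref{gap} give $\sum_{k\in F_0}\alpha(k)^2\geq c_0/2$. We also have $\alpha(k)\leq\alpha(e)$ for all $k$. Indeed, the matrix $[E((1\otimes u_s)\zeta(1\otimes u_t)^*)]_{s,t\in\{e,k\}}$ is positive, its diagonal entries have $2$-norm $\alpha(e)$, and its other entries have $2$-norm $\alpha(k)$. Hence $\alpha(e)^2\geq c_0/(2|F_0|)$.

Since $H\geq1$, we have $\zeta^2\leq(H^{1/2}SH^{1/2})^2$, and so $\zeta\leq H^{1/2}SH^{1/2}$. Applying $E$ gives $\alpha(e)\leq\|H\|\,\|E(S)\|_2$. This bounds $\|E(S_{\xi_i})\|_2$ from below, uniformly for $\omega$-almost every $i$.
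\end{proof}

\subsection{Proof of Theorem \ref{dichotomy}}

In this subsection $G$, $X$ and $B$ are as in Theorem \ref{dichotomy}, and $G$ is \emph{not} inner amenable. We must show that $G$ is collapsible. Fix a countable $\|\cdot\|_2$-dense subset $\mc U\subset\mc U(B)$.

\begin{lem}\label{vector}
There are a normal representation $M\subset\mb B(\mc H)$ and a unit vector $\xi\in\mc K^\omega$ with the following properties.
\begin{enumerate}
\item $\|y\xi\|=\|y\|_2$ for all $y\in M$.
\item $|\xi|$ is represented by functions $h_i\geq0$ with $\sum_th_i(t,x)^2=1$ for all $x\in X$.
\item For each $b\in\mc U$ there is $c_b\in\mc U(\mc C)$ with $b\xi=(1\otimes c_b)\xi$.
\item $\xi$ is balanced.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mc G\subset\mc N_M(B)$ be a countable subgroup generating $M$. Apply Theorem \ref{PV} to $Q=M$ and $D=\Delta(B)$. Its properties (2) and (3) pass to convex combinations of tails of the net. By Mazur's theorem we thus obtain a \emph{sequence} of normal states $\Omega_i$ with $\|\Omega_i\circ\Delta-\tau\|\to0$, which satisfies those two properties for the elements of $\Delta(\mc U)$ and of $\Delta(\mc G)$ respectively.

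Let $(\mc H,J)$ be the standard form of $N$. Then $\mc K$ is the standard form of $L(G)\ovt N$, with conjugation $\mc J$ satisfying $\mc JU_g\mc J=\rho_g\otimes Ju_gJ$. Let $\xi_i$ be the vector in the positive cone that implements $\Omega_i$, and let $\xi=(\xi_i)$.

Assertions (1) and (3) are immediate, because $P^{op}\subset\mc C$. The functions $n_i(x)=\sum_t|\xi_i|(t,x)^2$ tend to $1$ in $L^1(X)$. So (2) holds with $h_i=n_i^{-1/2}|\xi_i|$, taking $h_i(\cdot,x)=\delta_e$ when $n_i(x)=0$.

It remains to prove (4). Let $\mc C_0\subset\mc C$ be the $*$-algebra generated by $P^{op}$ and $JP^{op}J$. Then $1\otimes\mc C_0$ commutes with both $\Delta(M)$ and $\mc J\Delta(M)\mc J$. For $v\in\mc G$, property (3) of Theorem \ref{PV} and the Powers--St{\o}rmer inequality give
\[
v\xi=w_v\xi,\qquad\text{where } w_v=(1\otimes c_v)\,\mc J\Delta(v)^*\mc J\text{ for some unitary } c_v\in\mc C_0 .
\]
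Identify $\overline{M\xi}$ with $L^2(M)$, using (1). On this subspace $w_v$ acts as right multiplication by $v$. Hence the $*$-algebra $\mc W_1$ generated by the $w_v$ restricts to a weakly dense subalgebra of the right multiplications by $M$.

Fix $g\in G$. We use Kaplansky's density theorem, and the fact that a surjection of $C^*$-algebras maps the open unit ball onto the open unit ball. They give a contraction $w\in\mc W_1$ such that $w\xi$ and $w^*\xi$ are as close as we wish to $U_g\xi$ and $U_g^*\xi$. Write $w$ as a finite sum $\sum_j(1\otimes c_j)\mc J\Delta(x_j)\mc J$ with $c_j\in\mc C_0$ and $x_j\in M$.

Let $\varphi$ be finitely supported with $\|\varphi\|_{cb}\leq\Lambda$. The normal map $\rho_k\otimes c\mapsto\varphi(k)\rho_k\otimes c$ has norm at most $\Lambda$. It sends $w$ to
\[
w'=\sum_j(1\otimes c_j)\mc J\Delta(x_j')\mc J\in\mc W ,
\]
where $x_j'$ is obtained by multiplying the Fourier coefficients of $x_j$ by $\overline\varphi$. Since $\mc J\xi=\xi$, both $\|(w-w')\xi\|$ and $\|(w-w')^*\xi\|$ are at most $\sum_j\|c_j\|\,\|x_j-x_j'\|_2$. This tends to $0$ as $\varphi\to1$ pointwise. So $\xi$ is balanced, with $\kappa=\Lambda$.
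\end{proof}

We fix this vector $\xi$ and write $h=(h_i)=|\xi|$.

Let $\mc D^\infty=\ell^\infty(\mb N,\mc D)$, and let $\mathfrak D$ be the von Neumann algebra that it generates on $L^2(\mc D)^\omega$. Any finitely many vectors $f_j$ lie in the cyclic subspace of $\sum_j|f_j|$. It follows that $\mathfrak D$ is maximal abelian. The left action of $G$ and the right translations $\sigma_k$ extend to $\mathfrak D$.

For $\eta\in\mc K^\omega$ and $d\in\mc D^\infty$ we have $\langle d\eta,\eta\rangle=\langle d|\eta|,|\eta|\rangle$. So the representation of $\mc D^\infty$ on $\mc K^\omega$ extends to a normal representation of $\mathfrak D$. It is covariant for the unitaries $U_g$ and $\rho_k$, and it commutes with $1\otimes\mc C$. By Kaplansky's theorem, $|\chi\eta|=\chi|\eta|$ for all positive $\chi\in\mathfrak D$.

The next lemma is the invariant state argument of \cite{BIP21}, in our setting.

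\begin{lem}\label{invariant}
If $\chi\in\mathfrak D$ is fixed by all $\sigma_k$, then $\langle(g\cdot\chi)h,h\rangle=\langle\chi h,h\rangle$ for all $g\in G$.
\end{lem}

\begin{proof}
On $\mc K^\omega$, the algebra $\mc W$ commutes with $\chi$ and with $U_g$. Choose $w_n\in\mc W$ with $w_n\xi\to U_g\xi$ and $w_n^*\xi\to U_g^*\xi$. Then
\[
\langle\chi U_g\xi,U_g\xi\rangle=\lim_n\langle\chi U_g\xi,w_n\xi\rangle=\lim_n\langle\chi U_gw_n^*\xi,\xi\rangle=\langle\chi\xi,\xi\rangle .\qedhere
\]
\end{proof}

Call $f=(f_i)\in L^2(\mc D)^\omega$ \emph{admissible} if the representatives can be chosen with $\sum_t|f_i(t,x)|^2\leq C_f$ for a constant $C_f$ and all $i,x$. Let $\mc E_0$ be the closure of the space of admissible vectors, and put
\[
\mc E=\bigoplus_{g\in G}U_g\mc E_0\subset L^2(\mc A)^\omega .
\]
For admissible $f$ and $y\in M$, both $\|yf\|_2^2$ and $\|fy\|_2^2$ are at most $C_f\|y\|_2^2$. Hence $\mc E$ is invariant under left and right multiplication by $M$, and both actions are normal on $\mc E$. It is also invariant under the $\sigma_k$ and under multiplication by $\mc D^\infty$. Define
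\[
\mc E_c=\overline{\mathrm{span}}\,\{\zeta dU_g:\ \zeta\in\mc E\text{ commutes with } B,\ d\in\mc D^\infty,\ g\in G\}.
\]

This subspace is invariant under the $\sigma_k$ and under right multiplication by $\mc D^\infty$ and the $U_g$. By normality it is invariant under right multiplication by $M$. If $\zeta$ commutes with $B$ and $v\in\mc N_M(B)$, then $v\zeta=(v\zeta v^*)v$, and $v\zeta v^*$ commutes with $B$. Since $B$ is regular, $\mc E_c$ is invariant under left multiplication by $M$ as well.

We now upgrade Proposition \ref{sqrt} by cutting $\xi$ with a right invariant projection. Right invariant projections serve a similar purpose in \cite{DKE21}.

\begin{prop}\label{compact}
We have $h\in\mc E_c$.
\end{prop}

\begin{proof}
Let $z$ be the projection of $\mc E$ onto $\mc E_c$. It commutes with both actions of $M$, with the $\sigma_k$, and with right multiplication by $\mc D^\infty$. For $f\in\mc E_0$, write $zf=\sum_gU_g\,z_g(f)$ with $z_g(f)\in\mc E_0$, and extend $z_g$ by $0$ on the orthogonal complement of $\mc E_0$ in $L^2(\mc D)^\omega$. Each $z_g$ commutes with $\mc D^\infty$, so $z_g\in\mathfrak D$. Moreover $\sigma_k(z_g)=z_g$ and $s\cdot z_g=z_{sgs^{-1}}$.

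\textbf{Claim:} $z_gh=0$ for all $g\neq e$.

Suppose first that the action is free. For $a\in A$ and $f\in\mc E_0$ we have $af=fa$. Applying $z$ gives $(a-g^{-1}\cdot a)z_g=0$. By freeness there are projections $p_j\in A$ with sum $1$ and $p_j(g^{-1}\cdot p_j)=0$. Then $p_jz_g=0$ for all $j$. Since $A$ acts normally on $\mc E_0$, we get $z_g=0$.

Suppose next that $G$ is icc. The function $g\mapsto\|z_gh\|^2=\langle z_g^*z_gh,h\rangle$ is summable. By Lemma \ref{invariant} it is constant on conjugacy classes, so it vanishes for $g\neq e$. This proves the claim.

Let $p\in\mathfrak D$ be the supremum of the support projections of the $z_g$ with $g\neq e$. Then $ph=0$. The subspace $(1-p)\mc E_0$ is invariant under $z$, and on it $z$ acts as $z_e$. Hence $q=(1-p)(1-z_e)$ is a projection in $\mathfrak D$, and $qh=h-zh$ is orthogonal to $\mc E_c$. Note that $q$ is fixed by the left action of $G$ and by the $\sigma_k$.

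Assume, for a contradiction, that $qh\neq0$. On $\mc K^\omega$, the projection $q$ commutes with $\mc W$ and with the $C^*$-algebra $M_0$ generated by $A$ and the $u_g$. Thus $q\xi$ is a non-zero balanced vector, with $|q\xi|=qh$. Let $S=S_{q\xi}$, and let $\zeta$ be the orthogonal projection of $S$ onto $\mc E$. By \eqref{dom} and Proposition \ref{sqrt},
\begin{equation}\label{positive}
\langle\zeta,qh\rangle=\langle E(S),qh\rangle\geq\|E(S)\|_2^2>0 .
\end{equation}

Let $b\in\mc U$, and choose unitaries $b_n\in M_0$ with $\|b_n-b\|_2\to0$. By Lemma \ref{vector},
\[
\|b_nq\xi-(1\otimes c_b)q\xi\|\leq\|b_n\xi-b\xi\|\to0 .
\]
Hence $b_nSb_n^*\to S$. Projecting onto $\mc E$ gives $b_n\zeta b_n^*\to\zeta$. The actions of $M$ on $\mc E$ are normal, so $b\zeta b^*=\zeta$, and $\zeta$ commutes with all of $B$. Thus $\zeta\in\mc E_c$, which contradicts \eqref{positive}.
\end{proof}

The following consequence concerns only functions on $G\times X$. We write $b=\sum_gb_gu_g$ for the Fourier expansion of $b\in M$.

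\begin{lem}\label{tight}
Let $F\subset G$ be finite and $\eps>0$. There is an admissible $f=(f_i)$ with $f_i\geq 0$ such that, for all $b\in\mc U(B)$ and $s\in F$,
\[
\lim_{i\to\omega}\ \sum_{g\in G}\int_{\{s\cdot h_i>g\cdot f_i\}}|b_g|^2\,(s\cdot h_i)^2<\eps .
\]
\end{lem}

\begin{proof}
Choose $\delta>0$ with $9\delta^2<\eps$. For $s\in F$, the vector $s\cdot h=U_shU_s^*$ lies in $\mc E_c$. It is therefore within $\delta$ of a finite sum $\sum_j\zeta_jy_j$, where $\zeta_j\in\mc E$ commutes with $B$ and $y_j\in\ell^\infty(\mb N,\mc A)$. For every $b\in\mc U(B)$, the vector $b^*(s\cdot h)$ is then within $\delta$ of $\sum_j\zeta_jb^*y_j$.

Approximate each $\zeta_j$ by a finite sum $\sum_kf_{j,k}U_k$ with admissible coefficients, to within $\delta/(1+\sum_l\|y_l\|)$. Let $f'$ be the sum of all the $|f_{j,k}|$ that occur, for all $s\in F$. Then $f'$ is admissible, and each $f_{j,k}$ is the product of $f'$ and a contraction in $\mc D^\infty$. We obtain a constant $K_0>0$ with the following property. For all $b\in\mc U(B)$ and $s\in F$ there is $y\in\ell^\infty(\mb N,\mc A)$ with
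\[
\|y\|\leq K_0,\qquad\|b^*(s\cdot h)-f'y\|_2<2\delta .
\]
Put $f=(K_0/\delta)f'$.

Fix $b$ and $s$. Fix also an index $i$ for which the last inequality holds, as it does for $\omega$-almost every $i$, and drop it from the notation. Write $y=\sum_gU_g^*y_g$ with $y_g\in\mc D$. Then $\sum_g|y_g|^2=E(y^*y)\leq K_0^2$, and
\[
\sum_g\|\overline{b_g}\,(s\cdot h)-(g\cdot f')y_g\|_2^2=\|b^*(s\cdot h)-f'y\|_2^2<4\delta^2 .
\]
On the set $W_g=\{s\cdot h>g\cdot f\}$ we have $(g\cdot f')|y_g|\leq(\delta/K_0)(s\cdot h)|y_g|$. Hence $\sum_g\|1_{W_g}(g\cdot f')y_g\|_2^2\leq\delta^2$. The triangle inequality now gives $\sum_g\|1_{W_g}\overline{b_g}\,(s\cdot h)\|_2^2\leq9\delta^2$.
\end{proof}

In the last step, the selection rule for Poisson points is of the kind used for the ideal Poisson--Voronoi tessellations in \cite{FMW23}.

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Fix a non-empty finite set $F\subset G$ and $0<\eps<1$. Take $f$ from Lemma \ref{tight}, and put $\ell=\log(1/\eps)$. Choose $N\in\mb N$ so large that the $|F|$-th moment of a Poisson variable with mean $\ell C_f$ is less than $\eps N$.

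For $b\in\mc U(B)$, put $\kappa_b(g,x)=|b_g(x)|^2$. Then $\sum_g\kappa_b(g,x)=1$ almost everywhere. Since $B\not\prec_MA$, there are $b_n\in\mc U(B)$ with $\kappa_{b_n}\to0$ weakly in $L^2(G\times X)$. Hence some finite convex combination $\kappa$ of the functions $\kappa_b$ satisfies $4N\|\kappa\|_2^2<\eps$. Choose $i$ such that the inequality of Lemma \ref{tight} holds at $i$, for all $s\in F$ and for the finitely many unitaries involved. For $x\in X$, put
\[
m_g^x(t)=(g\cdot h_i)(t,x)^2,\qquad \tilde m_g^x(t)=(g\cdot f_i)(t,x)^2 .
\]
Then $m_g^x$ is a probability measure on $G$, the measure $\tilde m_g^x$ has mass at most $C_f$, and
\begin{equation}\label{dominated}
\int_X\sum_g\kappa(g,x)\,m_s^x\big(\{t:m_s^x(t)>\tilde m_g^x(t)\}\big)\,d\mu(x)<\eps\qquad(s\in F).
\end{equation}

Let $\Pi$ be a Poisson process on $G\times(0,\infty)$, independent of $x$, whose intensity is counting measure times Lebesgue measure. The group $G$ acts on the pairs $(x,\Pi)$ and preserves their law. For $g\in G$, let $\Psi(g)$ be the point $(t,r)\in\Pi$ that minimizes $r/m_g^x(t)$, and set $\Phi(g)=t$. Then $\Phi$ is a random map. Given $x$, the point $\Phi(g)$ has law $m_g^x$, and the minimum value is an exponential variable of mean $1$. Define the equivariant family of sets
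\[
V_g=\{(t,r)\in\Pi: r\leq\ell\,\tilde m_g^x(t)\}.
\]
Given $x$, the cardinality $|V_e|$ is a Poisson variable of mean at most $\ell C_f$.

Call a tuple in $\Pi^F$ \emph{popular} if it belongs to $V_g^F$ for at least $N$ elements $g\in G$. Fix $s_0\in F$, and let $\mc T$ be the set of tuples in $\Pi^F$ whose $s_0$-entry lies in $\{e\}\times(0,\infty)$. By invariance,
\[
N\cdot\mb E\,|\{\text{popular tuples in }\mc T\}|\leq\sum_g\mb E\,|V_g^F\cap\mc T|=\mb E\,|V_e|^{|F|}<\eps N .
\]
So the popular tuples project to a subset of $G^F$ of density less than $\eps$.

We next show that $(\Psi(s))_{s\in F}$ is popular with high probability. The point $\Psi(s)=(t,r)$ lies in $V_g$ as soon as $r\leq\ell\,m_s^x(t)$ and $m_s^x(t)\leq\tilde m_g^x(t)$. The first condition fails with probability $e^{-\ell}=\eps$. Let
\[
I=\{g\in G:\Psi(s)\in V_g\text{ for all } s\in F\},\qquad\kappa(I)=\sum_{g\in I}\kappa(g,x).
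\]
By \eqref{dominated}, $\mb E(1-\kappa(I))\leq2|F|\eps$. Hence $\kappa(I)\geq1/2$ outside an event of probability at most $4|F|\eps$. By the choice of $\kappa$, we also have $\sum_g\kappa(g,x)^2\leq1/(4N)$ outside an event of probability at most $\eps$. When both inequalities hold, Cauchy--Schwarz gives $|I|\geq N$.

Thus the set of $g\in G$ for which $(\Psi(gs))_{s\in F}$ is not popular has density at most $(4|F|+1)\eps$. Adding the two contributions gives $\dens\Phi[F]\leq(4|F|+2)\eps$. Since $\eps$ is arbitrary, $G$ is collapsible.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{betti}}

What remains is a dimension count, in the spirit of the vanishing theorems for amenable normal subgroups in \cite{CG86, BFS14}. A random map is chain homotopic to the identity, so the $\ell^2$-homology of $G$ cannot be larger than the image of that map.

\begin{prop}\label{acyclic}
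If $G$ is collapsible, then $\beta_n^{(2)}(G)=0$ for all $n\geq 1$.
\end{prop}

\begin{proof}
Fix $n$, a finite symmetric set $F\ni e$, and $\eps>0$. Let $k$ be the number of $G$-orbits in $\Sigma_F^n$. Choose a random map $\Phi$ with $\dens\Phi[F]<\eps$. Every orbit in $\Sigma_F^n$ has a representative with vertices in $F$. So $\Phi(\Sigma_F^n)$ is a union of $k$ equivariant images of $\Phi[F]$, and it has density at most $k\eps$.

Choose a finite set $F_1\ni e$ with $\mb P(\Phi(e)\notin F_1)<\eps$. Let $\Sigma'\subset\Sigma_F$ be the random subcomplex spanned by the vertices $g$ with $g^{-1}\Phi(g)\in F_1$. The set of $n$-simplices of $\Sigma_F$ outside $\Sigma'$ has density at most $(n+1)k\eps$. On the chains of $\Sigma'$, consider the chain map $\Phi_*$ and the prism operator
\[
\Theta(g_0,\dots,g_m)=\sum_{j=0}^m(-1)^j\big(g_0,\dots,g_j,\Phi(g_j),\dots,\Phi(g_m)\big).
\]
They satisfy $\partial\Theta+\Theta\partial=\Phi_*-\mathrm{id}$, and they take values in the chains of $\Sigma_{F'}$, where $F'=F_1^{-1}FF_1$. In each degree they are bounded for the $\ell^2$-norms, because each simplex occurs in the image of a bounded number of simplices.

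Let $W$ be the random space of all $z\in Z_F$ that are supported on $\Sigma'$ and satisfy $\Phi_*z=0$. By the rank-nullity formula,
\[
\dim W\geq\dim Z_F-(n+1)k\eps-k\eps .
\]
Every $z\in W$ equals $-\partial\Theta z$, so $W\subset Z_F\cap B_{F'}$. Hence
\[
\dim Z_F-\dim(Z_F\cap B_{F'})\leq(n+2)k\eps .
\]
Since $\eps$ is arbitrary, \eqref{CG} gives $\beta_n^{(2)}(G)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{TD} and Proposition \ref{acyclic}, $G$ is neither inner amenable nor collapsible. Let $G\acts X$ be free, ergodic and p.m.p., and let $B$ be a Cartan subalgebra of $M=L^\infty(X)\rtimes G$. Theorem \ref{dichotomy} gives $B\prec_ML^\infty(X)$. Hence $B$ is unitarily conjugate to $L^\infty(X)$, which proves (1).

For (2), apply Theorem \ref{dichotomy} with $X$ a single point. Every amenable regular subalgebra $B\subset L(G)$ then satisfies $B\prec_{L(G)}\mb C$, so it is not diffuse.
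\end{proof}

\begin{proof}[Proof of Corollary \ref{betti}]
There is nothing to prove if all $\ell^2$-Betti numbers of both groups vanish. Otherwise, after possibly exchanging the groups and replacing $t$ by $1/t$, we may assume that $G_1$ has a non-zero one. By Theorem \ref{main}, the isomorphism can be chosen to send $L^\infty(X_1)$ onto the amplification of $L^\infty(X_2)$. Thus the orbit equivalence relation of $G_1$ is isomorphic to the $t$-amplification of that of $G_2$. Gaboriau's theorem \cite{Ga02} gives $\beta_n^{(2)}(G_1)=\beta_n^{(2)}(G_2)/t$ for all $n$. The last assertion is the case where the two actions coincide.
\end{proof}

\end{document}
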